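\documentclass{amsart}
\usepackage{amssymb,latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\begin{document}
\title[Decay at one time and escape of mass]{Decay at one time and escape of mass\\
for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $u$ be a global solution, bounded in $H^1(\Rn)$, of an energy subcritical nonlinear
Schr\"odinger equation in dimension $n\le 3$. The nonlinearity may be focusing and of long range,
and the solution may be large. We prove that the mass of $u$ has a limiting distribution of
velocities. If $u\not\equiv 0$ and, at a single time, $u$ decays at a large enough exponential
rate in one direction, then a positive amount of mass escapes in that direction faster than any
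given speed. In particular, compactly supported or Gaussian data never evolve into a finite sum
of solitons or breathers alone.
\end{abstract}
\maketitle

\section{Introduction}\label{S:1}
Nonzero solutions of the focusing energy critical wave equation with compactly supported data
radiate: in at least one direction of time, some of their energy stays outside the light cone.
This is due to T. Duyckaerts, C.E. Kenig and F. Merle for radial solutions \cite{dkm}, as a step
towards soliton resolution, and to Z. Lei, X. Ren and Z. Yang without symmetry \cite{lry}. Their
arguments depend on the finite speed of propagation. For the equation
\begin{equation}\label{E:nls}
i\p_tu+\Delta u=f(|u|^2)u\quad\text{in}\ \ \Rn\times[0,\infty)\ ,
\end{equation}
the corresponding question is the following:

\medskip
{\it Let $u\not\equiv 0$ be a solution of \eqref{E:nls} which is bounded in $H^1$ and has
compactly supported data. Must a positive amount of mass leave every cone $|x|\le ct$? In
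particular, is it impossible for $u$ to end as a finite sum of solitons, or of other localized
structures, with nothing left over?}
\medskip

For the cubic equation on the line, the question can be treated by inverse scattering
\cite{zs,bjm}. To our knowledge it has been open for large solutions of non-integrable focusing
equations, whose long time behavior is mostly unknown. We answer it affirmatively, with compact
support relaxed to exponential decay in one direction.

Throughout, $f$ is real, $F(z)=f(|z|^2)z$ is of class $C^1$ on $\mathbb C=\R^2$, $F(0)=0$ and
\begin{equation}\label{E:f}
|F'(z)|\le C\left(|z|^{p_1-1}+|z|^{p_2-1}\right),\quad 1<p_1\le p_2<\infty\ ,\quad
p_2<5\ \text{if}\ n=3\ .
\end{equation}
A solution $u\in C([0,\infty);H^1(\Rn))$ is said to be \emph{bounded by $A$} if
$\|u(\,\cdot\,,t)\|_{H^1}\le A$ for all $t\ge 0$. When $n\ge 4$, and only then, we also require
$\|u(\,\cdot\,,t)\|_{C^\alpha}\le A$ for all $t\ge0$ and some fixed $\alpha\in(0,1)$.

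\begin{theorem}\label{T:1}
Let $u$ be a solution of \eqref{E:nls} bounded by $A$.
\begin{itemize}
\item As $t\to\infty$, the measures $\mu_t=t^n|u(ty,t)|^2\,dy$ converge weakly to a measure $\mu$
on $\Rn$ of total mass $\|u(\,\cdot\,,0)\|_{L^2}^2$.
\item There is $N$, depending only on $n$, $f$, $A$ and $\alpha$, with the following property. If
$u\not\equiv 0$ and
\begin{equation}\label{E:decay}
\int_{\Rn}e^{Nx\cdot\nu}|u(x,0)|^2\,dx<\infty
\end{equation}
for some unit vector $\nu$, then for every $c\in\R$
\begin{equation*}
\liminf_{t\to\infty}\int_{x\cdot\nu>ct}|u(x,t)|^2\,dx\ge\mu\left(\{y:y\cdot\nu>c\}\right)>0\ .
\end{equation*}
\end{itemize}
\end{theorem}

When $n\le 3$, every $H^1$ solution is global and bounded if $F(z)=|z|^{p-1}z$ is defocusing and
energy subcritical, or if $F(z)=-|z|^{p-1}z$ with $1<p<1+4/n$ \cite{c}. In these cases the
theorem covers all solutions. For larger focusing powers, the bound in $H^1$ is a hypothesis.

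The exponential scale in \eqref{E:decay} is optimal. The ground state of frequency $\omega$ of a
focusing power decays like $e^{-\sqrt\omega|x|}$, and its measure $\mu$ is a point mass. This
also shows that $N$ has to depend on $A$. The theorem does not describe the form in which the
fast mass travels, and we do not claim that it is asymptotic to a free wave.

The closest uniqueness theorems for Schr\"odinger equations assume information at two finite
times: vanishing on a half-space or outside a cone \cite{ik,kpv}, or Gaussian decay
\cite{ekpv1}. If $u$ scatters and the nonlinearity is of short range, the pseudo-conformal
transformation turns our question into one of that type. In the presence of a soliton, however,
the transformed solution blows up at one of the two times, and for small powers the transformed
potential is not integrable in time.

Concerning the first claim, T. Tao decomposed the bounded solutions of certain mass supercritical
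equations into a free wave and a weakly bound part \cite{t1,t2}, without determining the motion
of the latter. The measure $\mu$ is a nonlinear counterpart of the asymptotic velocity of
$N$-body scattering theory; see G.M. Graf \cite{gr} and J. Derezi\'nski \cite{d}.

For solutions which do not disperse, L. Escauriaza, C.E. Kenig, G. Ponce and L. Vega obtained
the following result in \cite{ekpv2}, and applied it to traveling waves and to profiles of
concentration:

\medskip
{\it Let $u$ be an $L^2$ solution of $i\p_tu+\Delta u=Vu$, with $V$ real and
$|V(x,t)|\le C(1+|x|)^{-1/2-\e}$. If $\sup_{t\ge 0}\int e^{\lambda|x|}|u(x,t)|^2\,dx$ is finite
for a sufficiently large $\lambda$, then $u\equiv 0$.}
\medskip

For \eqref{E:nls}, Theorem \ref{T:1} shows that decay at one time and in one direction is already
impossible, even when the solution consists of several pieces moving in an unspecified way. We
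write $B_R(x)$ for the ball of center $x$ and radius $R$.

\begin{theorem}\label{T:2}
Let $u\not\equiv 0$ be a solution of \eqref{E:nls} bounded by $A$. Suppose that there are $J\ge1$,
times $t_k\to\infty$, radii $R_k=o(t_k)$ and points $x_{1,k},\dots,x_{J,k}$ such that the mass of
$u(\,\cdot\,,t_k)$ outside $\bigcup_lB_{R_k}(x_{l,k})$ tends to zero.
\begin{itemize}
\item There are $v_1,\dots,v_J\in\Rn$ such that, for each $\e>0$, the mass of $u(\,\cdot\,,t)$
outside $\bigcup_lB_{\e t}(tv_l)$ tends to zero as $t\to\infty$.
\item With $N$ as in Theorem \ref{T:1}, $\int e^{Nx\cdot\nu}|u(x,t)|^2\,dx=\infty$ for every
$t\ge 0$ and every unit vector $\nu$.
\end{itemize}
\end{theorem}

The two claims of Theorem \ref{T:1} are proved in sections \ref{S:2} and \ref{S:3}, and Theorem
\ref{T:2} in section \ref{S:4}. Both parts of the main proof start from a function which would be
convex in time but for the focusing term and the uncertainty principle. We replace it by a
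penalized maximum, which selects points where the bad terms are small. In section \ref{S:2} the
maximum is taken over hyperplanes and selects one with little mass nearby. In section \ref{S:3} it
is taken over exponential weights, and selects one for which Heisenberg's inequality dominates the
nonlinearity.

\section{Proof of the First Part of Theorem \ref{T:1}}\label{S:2}
We use three lemmas. The first records the local conservation laws behind the virial identity
\cite{gl}, integrated over parallel hyperplanes as in \cite{pv}. It is the only place where
\eqref{E:f} and the dimension play a role.

Fix a direction, rotate it to the first axis and write $x=(r,x')\in\R\times\R^{n-1}$. With
$P(s)=sf(s)-\int_0^sf$, define the following functions of $(r,t)$:
\begin{gather*}
\rho=\int|u|^2\,dx'\ ,\quad j=2\int\operatorname{Im}(\bar u\,\p_ru)\,dx'\ ,\quad
k=4\int|\p_ru|^2\,dx'\ ,\\
Q=2\int P(|u|^2)\,dx'\ ,\quad m=\int_r^{r+1}\rho(s,t)\,ds\ ,\quad T=\int_r^\infty\rho(s,t)\,ds\ .
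\end{gather*}
There is no integration in $x'$ if $n=1$.

\begin{lemma}\label{L:laws}
In the sense of distributions,
\begin{equation}\label{E:laws}
\p_t\rho+\p_rj=0\ ,\quad \p_tj+\p_r\left(k-\p_r^2\rho+Q\right)=0\ .
\end{equation}
For every $v\in\R$, the function $k_v=k-2vj+v^2\rho$ satisfies
\begin{equation}\label{E:kv}
k_v\ge 0\ ,\quad (\p_r\rho)^2\le\rho\,k_v\ .
\end{equation}
Moreover, there are $\theta\in(0,1]$, $q>1$ and $C$, depending only on $n$, $f$, $A$ and $\alpha$,
and a function $M(t)\ge 1$, such that
\begin{equation}\label{E:Q}
|Q|\le M(t)\,\rho\,m^\theta\ ,\quad \sup_{t\ge 0}\int_t^{t+1}M^q\le C\ .
\end{equation}
\end{lemma}
\begin{proof}
Take $\alpha=1/2$ if $n\le 3$, and set $Y(t)=1+\|u(\,\cdot\,,t)\|_{C^\alpha}$. This function is
bounded if $n=1$ or $n\ge 4$. If $n=2,3$, the subcritical local theory bounds the Strichartz norms
of $u$ and $\nabla u$ on every time interval of length one in terms of $A$; see \cite[\S4.4]{c}
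and, for the endpoint, \cite{kt}. These include the norm of $u$ in $L^4_tW^{1,4}_x$ when $n=2$,
and in $L^2_tW^{1,6}_x$ when $n=3$. By Morrey's inequality, $\int_t^{t+1}Y^2\le C$ in all cases.

Let $\Sigma=[r,r+1]\times\R^{n-1}$. If $|u|=h$ at a point of $\Sigma$, then $|u|\ge h/2$ on a half
ball of radius $(h/2Y)^{1/\alpha}$ contained in $\Sigma$. Hence
\begin{equation}\label{E:slab}
\|u\|_{L^\infty(\Sigma)}\le C\|u\|_{L^l(\Sigma)}^{1-\beta}Y^\beta\ ,\quad
\beta=\frac n{n+\alpha l}\ ,\quad 2\le l<\infty\ .
\end{equation}
Use this with $l=6$ if $n=3$, and with $l$ large if $n\le 2$. By Sobolev's inequality,
$\|u\|_{L^\infty}\le CY^\beta$ with $\beta(p_2-1)<2$. The same holds with $\beta=0$ if $n\ge 4$.
Take a geometric mean of this bound and of \eqref{E:slab} for $l=2$, with a small weight on the
latter. We get, for some $\theta\in(0,1]$ and $\beta'\in(0,2)$,
\[
|u|^{p_1-1}+|u|^{p_2-1}\le Cm^\theta Y^{\beta'}\quad\text{on}\ \Sigma\ .
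\]
Since $|P(|z|^2)|\le C(|z|^{p_1+1}+|z|^{p_2+1})$, \eqref{E:Q} holds with $M=CY^{\beta'}$ and
$q=2/\beta'$.

We have also shown that $F(u)\in L^1_{\rm loc}([0,\infty);H^1)$. After mollifying $u$ in $x$, this
justifies the identities $\p_t|u|^2+2\operatorname{div}\operatorname{Im}(\bar u\nabla u)=0$ and
\[
2\p_t\operatorname{Im}(\bar u\,\p_ru)+4\operatorname{div}\operatorname{Re}(\p_r\bar u\,\nabla u)
-\p_r\Delta|u|^2+2\p_rP(|u|^2)=0\ .
\]
Integration in $x'$ gives \eqref{E:laws}. Finally, \eqref{E:kv} follows from
\[
k_v=\int|2\p_ru-ivu|^2\,dx'\ ,\quad \p_r\rho=\operatorname{Re}\int\bar u\,(2\p_ru-ivu)\,dx'\ .
\qedhere
\]
\end{proof}

The laws \eqref{E:laws} have the potential
\[
\Phi(r,t)=-\int_0^rT(s,0)\,ds+\int_0^t\int_r^\infty j(s,t')\,ds\,dt'\ .
\]
It satisfies $\Phi(0,0)=0$, $\p_r\Phi=-T$, $\p_r^2\Phi=\rho$ and $|\p_r\Phi|+|\p_t\Phi|\le 3A^2$.
For each constant $v$,
\begin{equation}\label{E:hess}
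(\p_t+v\p_r)^2\Phi=k_v-\p_r^2\rho+Q\ .
\end{equation}

The next lemma is a standard test for convexity.
\begin{lemma}\label{L:test}
Let $H$ be continuous on an interval. Suppose that each interior point $t_0$ has a neighborhood on
which $H$ lies above a convex function that agrees with $H$ at $t_0$. Then $H$ is convex.
\end{lemma}
\begin{proof}
Otherwise, for some affine function $\ell$ and some $\e>0$, the function $H-\ell+\e t^2$ has a
local maximum at an interior point. A strictly convex function would then have a local maximum at
that point.
\end{proof}

The last two terms in \eqref{E:hess} have no sign, and need not be small. Nevertheless, $\Phi$ is
convex at large scales, up to a sublinear error. We prove this with the sup-convolution of
\cite{ll}. It plays the part of Graf's convex function \cite{gr}, which separates clusters of
particles only where they are far apart.

\begin{lemma}\label{L:convex}
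Let $\delta=\theta/(4+\theta)$. For every affine function $\ell(t)=r_0+vt$, every $S\ge 1$ and
$0\le t\le S$,
\[
\Phi(\ell(t),t)\le\left(1-\tfrac tS\right)\Phi(\ell(0),0)+\tfrac tS\,\Phi(\ell(S),S)
+CS^{1-\delta}\ ,
\]
with $C$ independent of $\ell$, $S$ and $t$.
\end{lemma}
\begin{proof}
Let $\chi\ge 0$ be smooth, supported in $[-1,1]$ and of integral one. For $L\ge 1$, a subscript $L$
denotes convolution in $r$ with $L^{-1}\chi(\cdot/L)$. Set
\[
H(t)=\max_{r\in\R}\left[\Phi_L(r,t)-\frac{(r-\ell(t))^2}{2L^2}\right].
\]
As $\Phi$ is Lipschitz, $H$ is continuous and $|H(t)-\Phi(\ell(t),t)|\le CL^2$.

Fix $t_0>0$ and a point $X$ where the maximum is attained at time $t_0$. Comparison with the
points $X\pm4L$ gives, at that time,
\begin{align*}
16&\ge\Phi_L(X+4L)+\Phi_L(X-4L)-2\Phi_L(X)\\
&=\int(4L-|r-X|)_+\,\rho_L\,dr\ge L\int_{|r-X|\le 2L}\rho\,dr\ .
\end{align*}
Put $X(t)=X+v(t-t_0)$. By continuity, the integral of $\rho(\,\cdot\,,t)$ over $|r-X(t)|\le 2L$ is
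at most $17/L$ for $t$ near $t_0$. For these times, \eqref{E:Q} gives
\[
|\p_r^2\rho_L(X(t),t)|\le CL^{-4}\ ,\quad |Q_L(X(t),t)|\le CM(t)L^{-2-\theta}\ .
\]
By \eqref{E:hess} and \eqref{E:kv},
\[
\frac{d^2}{dt^2}\,\Phi_L(X(t),t)\ge-C_1M(t)L^{-2-\theta}
\]
near $t_0$, where $C_1$ does not depend on $t_0$, $\ell$ or $L$. Now $X(t)-\ell(t)$ is constant, so
$H(t)\ge\Phi_L(X(t),t)-(X-\ell(t_0))^2/2L^2$, with equality at $t_0$. Lemma \ref{L:test} shows that
\[
H(t)+C_1L^{-2-\theta}\int_0^t(t-s)M(s)\,ds
\]
is convex. On $[0,S]$ it differs from $\Phi(\ell(t),t)$ by at most $C(L^2+L^{-2-\theta}S^2)$. The
choice $L^{4+\theta}=S^2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{T:1}]
Set $\Psi(v,t)=\Phi(vt,t)/t$, which is bounded for each $v$. Lemma \ref{L:convex} with
$\ell(t)=vt$ gives $\Psi(v,t)\le\Psi(v,S)+Ct^{-\delta}$ when $1\le t\le S\le 2t$. Summing over
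dyadic intervals, the same holds for all $S\ge t\ge 1$. Therefore the limit
$\Psi(v)=\lim_{t\to\infty}\Psi(v,t)$ exists, and
\begin{equation}\label{E:rate}
\Psi(v,t)\le\Psi(v)+Ct^{-\delta}\ ,\ \text{when}\ t\ge 1\ .
\end{equation}
The first marginal of $\mu_t$ has density $t\rho(vt,t)=\p_v^2\Psi(v,t)$. Thus, it converges to
$\Psi''$ in the sense of distributions.

Testing the local conservation of mass against a cutoff at scale $R$ gives
\begin{equation}\label{E:tight}
\int_{|x|>2R}|u(x,t)|^2\,dx\le\int_{|x|>R}|u(x,0)|^2\,dx+\frac{CA^2t}R\ .
\end{equation}
Hence the family $\{\mu_t\}_{t\ge 1}$ is tight. The direction was arbitrary, so all its limit
points as $t\to\infty$ have the same projection on every line. They have then the same Fourier
transform, and so they coincide.
\end{proof}

\section{Proof of the Second Part of Theorem \ref{T:1}}\label{S:3}
The first inequality in the second claim follows from weak convergence, because the half-space is
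open. To prove the other one we argue by contradiction. In this section $\nu$ is the first
coordinate vector, $N\ge 1$ is a number to be chosen at the end, and we assume that
\begin{equation}\label{E:hyp}
u\not\equiv 0\ ,\quad\int e^{Nr}\rho(r,0)\,dr<\infty\ ,\quad\mu(\{y_1>c_0\})=0\ \text{for some}\
c_0\ge 1\ .
\end{equation}
The constants $C$ may now depend on $u$, $N$ and $c_0$.

By \eqref{E:hyp}, $\Phi(r,t)$ has a finite limit as $r\to+\infty$, which is independent of $t$. We
subtract it from $\Phi$. This does not affect Lemma \ref{L:convex}, $\Psi(v)$ or \eqref{E:rate},
and it gives
\begin{equation}\label{E:Phi}
\Phi(r,t)=\int(s-r)_+\,\rho(s,t)\,ds\ ,\quad rT(2r,t)\le\Phi(r,t)\ \text{for}\ r>0\ .
\end{equation}

Lemmas \ref{L:first}, \ref{L:weight} and \ref{L:exp} show that the exponential moment in
\eqref{E:hyp} persists, with half the exponent, and grows at most exponentially in time. Lemma
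\ref{L:freq} will then force it to grow faster.

For $\gamma>0$, we say that $(D_\gamma)$ holds if there are $c\ge c_0$ and $C$ such that
\begin{equation}\label{E:D}
T(r,t)\le Cr^{-\gamma}\ ,\ \text{when}\ t\ge 0\ \text{and}\ r\ge c(1+t)\ .
\end{equation}

\begin{lemma}\label{L:first}
We have $\Phi(c_0S,t)\le CS^{1-\delta}$, when $S\ge 1$ and $0\le t\le S$. Consequently,
$(D_\delta)$ holds.
\end{lemma}
\begin{proof}
For $v>c_0$, $\p_v\Psi(v,t)=-T(vt,t)$ tends to zero. So $\Psi$ is constant on $[c_0,\infty)$. On the
other hand, $|\p_t\Phi|\le 2AT^{1/2}$, whence
\[
0\le\Phi(vt,t)\le\Phi(vt,0)+2At\sup_{0\le s\le t}T(vt,s)^{1/2}\ .
\]
With \eqref{E:tight}, this yields $0\le\Psi(v)\le Cv^{-1/2}$ for $v>0$. It follows that
$\Psi(c_0)=0$, and \eqref{E:rate} gives $\Phi(c_0S,S)\le CS^{1-\delta}$. Apply Lemma
\ref{L:convex} to the constant function $\ell=c_0S$ to get the first assertion. The second one
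follows from \eqref{E:Phi}, with $c=2c_0$.
\end{proof}

The next lemma averages \eqref{E:hess} over the lines issuing from the point $(0,-S)$.

\begin{lemma}\label{L:weight}
Assume \eqref{E:D}. Let $S\ge 1$, and let $b$ be a real Schwartz function which vanishes on
$(-\infty,0]$. With $\tau=t+S$, set
\begin{align*}
Z(t)&=\int b(v)^2\,\Phi((c+v)\tau,t)\,dv\ ,\\
E(t)&=\frac1\tau\int\left[\frac2{\tau^2}\left|b'^2-bb''\right|+M(t)\,T(c\tau,t)^\theta\,b^2\right]
\rho(r,t)\,dr\ ,
\end{align*}
where, in the last integral, $b$ and its derivatives are evaluated at $v=r/\tau-c$. Then
$Z(t)=o(t)$ as $t\to\infty$, and
\[
Z(t)\le Z(0)+t\int_0^\infty E(s)\,ds\ ,\ \text{when}\ t\ge 0\ .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{L:first}, $0\le Z(t)\le\|b\|_{L^2}^2\Phi(c_0\tau,t)=o(t)$. By \eqref{E:hess},
\[
Z''(t)=\frac1\tau\int b^2\left(k_{c+v}-\p_r^2\rho+Q\right)dr\ .
\]
Regard $b$ as a function of $r$. From \eqref{E:kv} and completion of the square,
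\[
b^2k_{c+v}\ge-2\,\p_r(b^2)\,\p_r\rho-4(\p_rb)^2\rho\ .
\]
Integration by parts then gives
\[
\int b^2\left(k_{c+v}-\p_r^2\rho\right)dr\ge\int\left[\p_r^2(b^2)-4(\p_rb)^2\right]\rho\,dr
=\frac2{\tau^2}\int\left(bb''-b'^2\right)\rho\,dr\ .
\]
Since $m\le T(c\tau,t)$ on the support of $b$, \eqref{E:Q} implies $Z''\ge-E$. The function $E$ is
integrable, by \eqref{E:D} and \eqref{E:Q}. Therefore
$Z(t)-\int_0^t\int_s^\infty E(s')\,ds'\,ds$ is convex and $o(t)$, and so it is nonincreasing.
\end{proof}

\begin{lemma}\label{L:exp}
For all $t\ge 0$, $\int e^{Nr/2}\rho(r,t)\,dr\le e^{C(1+t)}$.
\end{lemma}
\begin{proof}
We use repeatedly that $\int_0^\infty M(t)(t+S)^{-1-a}\,dt\le C_aS^{-a}$, when $a>0$ and $S\ge 1$.

First we show that $(D_\gamma)$ holds for every $\gamma$. Assume \eqref{E:D}, and apply Lemma
\ref{L:weight} with a fixed $b$ supported in $[0,1]$ and with $\int b^2=1$. Then
\[
E(t)\le CM(t)\,\tau^{-1-\gamma'}\ ,\quad\gamma'=\min\{\gamma+2,(1+\theta)\gamma\}\ ,
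\]
and $Z(0)\le\Phi(cS,0)\le Ce^{-NS}$. Hence
\[
\Phi(2(c+1)S,t)\le Z(t)\le CS^{1-\gamma'}\ ,\ \text{when}\ 0\le t\le S\ .
\]
By \eqref{E:Phi}, $(D_{\gamma'})$ holds, with $c$ replaced by $4(c+1)$. Starting from Lemma
\ref{L:first}, we reach any exponent in finitely many steps.

Fix now $c$ for which \eqref{E:D} holds with $\gamma=3/\theta$. Let $\chi$ be smooth,
$0\le\chi\le 1$, $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $0<\e\le 1$, apply
Lemma \ref{L:weight} with
\[
b(v)=\chi(v)\,e^{(\sigma v-\e v^2)/2}\ ,\quad\sigma=NS\ .
\]
The constants below do not depend on $S$ or $\e$. We have
\[
b'^2-bb''=e^{\sigma v-\e v^2}\left(\chi'^2-\chi\chi''+\e\chi^2\right).
\]
This equals $\e b^2$ for $v\ge 1$, and is at most $Ce^{2\sigma}$ in absolute value for $v\le 2$. By
\eqref{E:Phi},
\[
\frac{Z(t)}\tau=\int W(v)\,\rho\,dr\ ,\quad W(v)=\int(v-v')_+\,b(v')^2\,dv'\le e^{\sigma v}\ .
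\]
If $v\ge 2$, then $b(v')^2\ge b(v)^2/e$ for $v'\in[v-1/\sigma,v]$. Thus
\begin{equation}\label{E:bW}
b(v)^2\le C\sigma^2W(v)\ ,\ \text{when}\ v\ge 2\ .
\end{equation}
Let $\Theta=\sup_{t\ge 0}Z(t)/\tau$, which is finite. Splitting the integral in $E$ at $v=2$, we
find
\[
E(t)\le C\sigma^2\left(\e\tau^{-3}+M(t)\tau^{-4}\right)\Theta+Ce^{2\sigma}M(t)\tau^{-3}\ .
\]
Also, $Z(0)/S\le\int e^{Nr}\rho(r,0)\,dr$. Lemma \ref{L:weight} now yields
\[
\Theta\le CN^2\left(\e+S^{-1}\right)\Theta+Ce^{2\sigma}\ .
\]
For $\e$ small and $S$ large, $\Theta\le Ce^{2\sigma}$. Use \eqref{E:bW} and let $\e\to 0$ to obtain
\[
\int e^{\sigma(r/\tau-c)}\rho(r,t)\,dr\le C\sigma^2e^{2\sigma}\ .
\]
When $t\le S$ and $r\ge 0$, we have $\sigma r/\tau\ge Nr/2$. Therefore
$\int e^{Nr/2}\rho(r,t)\,dr\le e^{CS}$ for all large $S$ and $0\le t\le S$.
\end{proof}

For $0\le\lambda<N/2$, define
\[
I(\lambda,t)=\int e^{\lambda r}\rho(r,t)\,dr\ ,\quad
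g(\lambda,t)=\log\frac{I(\lambda,t)}{I(0,t)}\ .
\]
The denominator is the conserved mass. By Lemma \ref{L:exp}, $g$ and its derivatives in $\lambda$
are continuous for $0<\lambda<N/2$ and $t\ge 0$. Moreover, $\p_\lambda^2g>0$, since it is the
variance of $r$ for the probability density $e^{\lambda r}\rho/I$.

Logarithmic convexity in time of weighted norms is the method used in \cite{ekpv1}. The version
we need keeps the positive term and compares it with the convexity in $\lambda$.

\begin{lemma}\label{L:freq}
Let $\kappa=1/(1+\theta)$ and $M_1=A^{2\theta}M$. For $0<\lambda<N/2$, the function
$g(\lambda,\cdot\,)$ belongs to $W^{2,1}_{\rm loc}(0,\infty)$, and
\[
\p_t^2g(\lambda,t)\ge\frac{\lambda^2}{\p_\lambda^2g(\lambda,t)}
-\lambda^2M_1(t)\exp\left(\frac{g(\kappa\lambda,t)}\kappa-g(\lambda,t)\right).
\]
\end{lemma}
\begin{proof}
We have $m\le T\le e^{-\kappa\lambda r}I(\kappa\lambda,t)$ and
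$\lambda-\theta\kappa\lambda=\kappa\lambda$. So \eqref{E:Q} gives
\begin{equation}\label{E:Qexp}
\int e^{\lambda r}|Q|\,dr\le M(t)\,I(\kappa\lambda,t)^{1+\theta}\ .
\end{equation}
Observe that $I=\lambda^2\int e^{\lambda r}\Phi\,dr$. Test \eqref{E:hess}, with $v=0$, against
$e^{\lambda r}\zeta(r/R)$ times a nonnegative test function of $t$, where $\zeta$ is a standard
cutoff, and let $R\to\infty$. The terms containing $\Phi$, $\rho$ and $Q$ converge, by Lemma
\ref{L:exp} and \eqref{E:Qexp}. As $k\ge 0$, monotone convergence shows that
$\int e^{\lambda r}k\,dr$ is locally integrable in time, and that
\[
\p_t^2I=\lambda^2\int e^{\lambda r}\left(k-\lambda^2\rho+Q\right)dr\ .
\]
In the same way, $\p_tI=\lambda\int e^{\lambda r}j\,dr$. Set $w=e^{\lambda r/2}u$ and
$\xi=I^{-1}\operatorname{Im}\int\bar w\,\p_rw\,dx$. For almost every $t$, these identities read
\[
\p_tI=2\lambda\xi I\ ,\quad\p_t^2I=4\lambda^2\|\p_rw\|_{L^2}^2+\lambda^2\int e^{\lambda r}Q\,dr\ .
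\]
Consequently,
\[
\p_t^2g=\frac{4\lambda^2}I\,\|(\p_r-i\xi)w\|_{L^2}^2+\frac{\lambda^2}I\int e^{\lambda r}Q\,dr\ .
\]
With $\bar r=\p_\lambda g$, we have $\|(r-\bar r)w\|_{L^2}^2=I\,\p_\lambda^2g$. The lemma follows
from Heisenberg's inequality $I\le 2\|(r-\bar r)w\|_{L^2}\|(\p_r-i\xi)w\|_{L^2}$, from
\eqref{E:Qexp} and from $I(0,t)\le A^2$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{T:1}]
Write $N=4\Lambda$, with $\Lambda\ge 1$. Extend $M_1$ by zero to negative times and set
\[
\omega=\sup_{t\in\R}\int_{|t'-t|\le\Lambda^{-2}}M_1(t')\,dt'\ .
\]
By \eqref{E:Q}, $\omega\to 0$ as $\Lambda\to\infty$, at a rate which depends only on $n$, $f$, $A$
and $\alpha$. It is therefore enough to show that \eqref{E:hyp} is impossible when $\omega$ is
below a positive number which depends only on $\theta$. We assume from the start that
$\omega\le 1$.

For $0<s\le 1$, put $G(s,t)=g(\Lambda s,t)$ and $\varphi(s,t)=G(s,t)/s$. Since $G$ is strictly
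convex in $s$ and vanishes at $s=0$,
\begin{equation}\label{E:phis}
\p_s\varphi>0\ ,\quad\p_s^2G=s\,\p_s^2\varphi+2\,\p_s\varphi\ .
\end{equation}
For $\kappa\le s\le 1$, we have
$s\left(\varphi(s,t)-\varphi(\kappa s,t)\right)\ge\kappa\left(\varphi(s,t)-\varphi(\kappa,t)\right)$.
Lemma \ref{L:freq} then gives
\begin{equation}\label{E:phitt}
\p_t^2\varphi(s,t)\ge\frac{\kappa\Lambda^4}{\p_s^2G(s,t)}
-\Lambda^2M_1(t)\,e^{-\kappa(\varphi(s,t)-\varphi(\kappa,t))}\ .
\end{equation}
By \eqref{E:tight}, half of the mass lies in $|x|\le C(1+t)$. This and Lemma \ref{L:exp} imply
\begin{equation}\label{E:linear}
|\varphi(s,t)|\le C(1+t)\ ,\ \text{when}\ \kappa\le s\le 1\ ,\ t\ge 0\ .
\end{equation}

Because $M_1$ may be unbounded, we need a corrector which replaces it by a local average. Let
\[
\eta(t)=-\frac12\int\left(1-\Lambda^2|t-t'|\right)_+^2M_1(t')\,dt'\ .
\]
Differentiating the kernel twice,
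\begin{equation}\label{E:eta}
-\tfrac12\le\eta\le 0\ ,\quad
\eta''=2\Lambda^2M_1-\Lambda^4\int_{|t'-t|\le\Lambda^{-2}}M_1\,dt'\ge 2\Lambda^2M_1-\Lambda^4\omega\ .
\end{equation}
Let $\kappa_1=(1+\kappa)/2$. For $\kappa\le y<\kappa_1$, set
\[
h(y)=\frac{(y-\kappa)^2}{\kappa_1-y}\ ,\quad\tilde h(y,t)=h(y)-\eta(t)\,e^{-\kappa h(y)}\ .
\]
The derivatives $h'$ and $h''$ are bounded by multiples of $(1+h)^2$ and $(1+h)^3$. Hence there is
$C_0$, depending only on $\theta$, such that
\begin{equation}\label{E:h}
|\p_y^2\tilde h|+2|\p_y\tilde h|\le C_0\,e^{\kappa h}\ .
\end{equation}
Note also that $\p_y\tilde h(\kappa,t)=0$. Our smallness condition is $\omega\le\kappa/(4C_0)$.

For a large constant $B$, consider
\[
U(s,y,t)=\varphi(s,t)-B(1+t)(s-y)^2-\tilde h(y,t)\ ,\quad
K(t)=\max_{\substack{\kappa\le s\le 1\\ \kappa\le y<\kappa_1}}U(s,y,t)\ .
\]
The maximum is attained, because $h(y)\to\infty$ as $y\to\kappa_1$. The function $K$ is
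continuous, and $K(t)\le C(1+t)$ by \eqref{E:linear}.

Fix $t_0>0$ and a point $(s,y)$ where the maximum is attained at time $t_0$. Comparison with
$(\kappa,\kappa)$ gives
\begin{equation}\label{E:compare}
\varphi(s,t_0)-\varphi(\kappa,t_0)\ge B(1+t_0)(s-y)^2+h(y)-\tfrac12\ .
\end{equation}
By \eqref{E:linear}, we can choose $B$, independently of $t_0$, so that \eqref{E:compare} excludes
$s=1$. Then $\p_sU\le 0$ at the maximum, and \eqref{E:phis} forces $s>y$. If $y$ were equal to
$\kappa$, we would have $\p_yU>0$. So $(s,y)$ is an interior point.

The first order conditions, and the second order conditions in the directions $(1,0)$ and $(1,1)$,
give at this point
\[
\p_s\varphi=2B(1+t_0)(s-y)=\p_y\tilde h\ ,\quad
\p_s^2\varphi\le\min\left\{2B(1+t_0),\ \p_y^2\tilde h\right\}.
\]
From \eqref{E:phis} and \eqref{E:h}, the number $\Gamma=\p_s^2G(s,t_0)$ satisfies
\begin{equation}\label{E:Gamma}
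0<\Gamma\le\min\left\{6B(1+t_0),\ C_0\,e^{\kappa h(y)}\right\}.
\end{equation}

Keep $(s,y)$ fixed and let $t$ vary near $t_0$. By continuity, \eqref{E:compare} and $\sqrt e<2$,
\[
\p_s^2G(s,t)\le 2\Gamma\ ,\quad e^{-\kappa(\varphi(s,t)-\varphi(\kappa,t))}\le 2e^{-\kappa h(y)}\ .
\]
Now $\p_t^2U=\p_t^2\varphi+\eta''e^{-\kappa h(y)}$. When \eqref{E:phitt} and \eqref{E:eta} are
inserted here, the terms with $M_1$ cancel. Using \eqref{E:Gamma}, we are left with
\[
\p_t^2U(s,y,t)\ge\Lambda^4\left(\frac\kappa{2\Gamma}-\omega\,e^{-\kappa h(y)}\right)
\ge\frac{\kappa\Lambda^4}{4\Gamma}\ge\frac{\kappa\Lambda^4}{24B(1+t_0)}\ .
\]
Let $c_1=\kappa\Lambda^4/(48B)$. Then $U(s,y,t)-c_1(1+t)\log(1+t)$ is convex near $t_0$. As
$K(t)\ge U(s,y,t)$, with equality at $t_0$, Lemma \ref{L:test} shows that
\[
K(t)-c_1(1+t)\log(1+t)
\]
is convex on $(0,\infty)$. It is therefore bounded below by an affine function. This contradicts
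$K(t)\le C(1+t)$.
\end{proof}

\section{Proof of Theorem \ref{T:2}}\label{S:4}
Both claims come from identifying the measure $\mu$ along the given sequence of times.
\begin{proof}[Proof of Theorem \ref{T:2}]
Pass to a subsequence along which each $x_{l,k}/t_k$ either converges to some $v_l\in\Rn$ or tends
to infinity. In the second case set $v_l=0$. If $\phi$ is continuous and compactly supported in
$\Rn\setminus\{v_1,\dots,v_J\}$, its support misses the balls $B_{R_k/t_k}(x_{l,k}/t_k)$ for large
$k$. Thus $\int\phi\,d\mu=\lim_k\int\phi\,d\mu_{t_k}=0$, and $\mu$ is supported in
$\{v_1,\dots,v_J\}$. The first claim follows from the weak convergence of $\mu_t$ to $\mu$, which
preserves the total mass.

For $t_0\ge 0$, the function $u(x,t+t_0)$ is a nonzero solution bounded by $A$, and it has the same
limiting measure $\mu$. This measure vanishes on $\{y\cdot\nu>c\}$ for large $c$, whatever the unit
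vector $\nu$. By the second part of Theorem \ref{T:1}, \eqref{E:decay} fails for
$u(\,\cdot\,,t_0)$.
\end{proof}

\end{document}
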